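\documentclass[10pt]{amsart}
\usepackage{geometry,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\tol}{\mathrm{tol}}
\newcommand{\tz}{\tilde\zeta}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The cost of predicting large scale averages]{The cost of predicting large scale averages of planar Navier--Stokes flows: sharp exponential growth in the Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much must be known about the initial state of an unforced planar flow with viscosity $\mu$ in order to predict one smooth average of its velocity to a fixed tolerance. If the initial vorticity is bounded in $L^p$, $2\le p<\infty$, then $\exp(C\mu^{-1/p}|\log\mu|)$ linear measurements suffice. We prove that the exponent $1/p$ is optimal, for every nontrivial average and among all adaptive methods. The same exponent governs the stability of the average under perturbations of the data. On these classes of flows, no turbulence model or numerical method can therefore guarantee a small fixed error with a resolution that is polynomial in the Reynolds number.
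\end{abstract}

\maketitle

\section{Introduction}
Large eddy simulation (LES) rests on the expectation that averages of a turbulent flow can be computed at a cost that depends weakly, if at all, on the Reynolds number. A direct simulation, which resolves the viscous length scale, is expected to succeed at polynomial cost. Both expectations concern stability. Hoffman and Johnson \cite{HJ} argued from computed dual solutions that mean values are much less sensitive than point values. Burman, Hansbo and Larson \cite{BHL} proved that, for flows with a spectral gap, the Gronwall factor of the Smagorinsky model involves only the large scale gradient. They pointed out that no quantity of interest was known to satisfy a stability estimate with moderate growth at high Reynolds number, and they suggested that averages should benefit from cancellation. Burman and Heimann \cite{BH} have recently identified the same missing estimate as the obstacle to an error analysis of LES.

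The opposite expectation goes back to Lorenz \cite{Lo}, who argued that errors travel from arbitrarily small scales to the largest ones in finite time. For the unforced planar Euler equations such cascades have now been constructed by Coiculescu \cite{Co}, by Choi \cite{Ch}, and by Hou, Qin, Song and Zhang \cite{HQSZ}. They give non-uniqueness with vorticity in $L^p$. At positive viscosity the solution is unique and the question becomes quantitative. Albritton, Colombo and Mescolini \cite{ACM} found that, near Vishik's forced example \cite{Vi}, the critical size of a perturbation is a power of the viscosity. These results leave open whether a resolution polynomial in the Reynolds number always suffices.

\paragraph{\bf Main results and outline}
Let $\mathcal N(\tol,\mu)$ be the number of linear measurements of the initial datum needed to predict a given average within $\tol$, for all data with localized vorticity bounded in $L^p$. We prove that for every $\alpha<1/p$, every sufficiently small fixed tolerance, and all small $\mu$,
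\begin{equation}\label{eq:main}
\exp(\mu^{-\alpha})\le \mathcal N(\tol,\mu)\le \exp(C\mu^{-1/p}|\log\mu|).
\end{equation}
The upper bound (Theorem \ref{thm:upper}) comes from an a priori version of the scale separation argument of \cite{BHL}. The lower bound (Theorem \ref{thm:lower}) is the main result. It also shows that perturbations of size $\exp(-\mu^{-\alpha})$ can change the average by a fixed amount. In the worst case, averaging thus does not improve the power of $\mu$ in the Gronwall exponent. For $p=3$ the flows are bounded in $W^{1,3}$, as assumed in \cite{BHL}, and hence in the Kolmogorov class $C^{1/3}$, uniformly in time and viscosity.

The proof joins three mechanisms.
\begin{enumerate}
\item Fine oscillations that escape all the measurements are dissipated almost at once. Their Reynolds stress leaves a smooth, exponentially small perturbation (Section \ref{sec:pert}).
\item A self-similar viscous vortex, which we call the core, amplifies this perturbation by a factor exceeding $\exp(\mu^{-\alpha})$. The core slows down as it decays, and this allows it to pass the perturbation to a much slower structure (Section \ref{sec:core}).
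\item Nested unstable rings carry the perturbation to a scale independent of $\mu$ (Section \ref{sec:lower}).
\end{enumerate}
The third mechanism is a viscous version of the relay of rings in \cite{Co}; we give a self-contained proof of the form needed here. The amplitudes of the rings increase only slowly towards the origin, so the relay does not give the exponent $1/p$. That exponent, and the bound against arbitrary measurements, come from the first two mechanisms. The linear theory is in Section \ref{sec:lin} and the Appendix.

\section{Navier--Stokes model problem}
Let $I=[0,T]$. We consider the vorticity equation
\begin{equation}\label{eq:NS}
\partial_t\omega+u\cdot\nabla\omega=\mu\Delta\omega,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad\text{in }\R^2\times I .
\end{equation}
For $2\le p<\infty$, let $\mathcal K_p$ be the set of Schwartz functions $\omega_0$ with zero mean and $\|e^{|x|}\omega_0\|_{L^p}\le1$. The solutions with such data are global and smooth. Their velocities are bounded in $L^2\cap W^{1,p}$ uniformly in $t$ and $\mu$, so $\mu^{-1}$ plays the role of the Reynolds number.

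We write $(f,g)=\int f\cdot g\,\mathrm dx$, without complex conjugation. The quantity of interest is either of
\begin{equation}\label{eq:J}
J(u)=(u(T),\Theta),\qquad J(u)=\frac1T\int_I(u(t),\Theta)\,\mathrm dt ,
\end{equation}
where $\Theta$ is a fixed Schwartz vector field with $\curl\Theta\not\equiv0$. If $\curl\Theta\equiv0$, then $J=0$.

A \emph{method with $k$ measurements} evaluates $k$ real linear functionals of $\omega_0$ and returns an arbitrary function of their values \cite{TWW}. Each functional may depend on $\mu$, on $J$, and on the values already obtained. This covers every scheme that starts from a projection of the datum onto a space of dimension $k$, whatever turbulence model or stabilization is used afterwards. We let $\mathcal N(\tol,\mu)$ be the least $k$ for which some method has error at most $\tol$ in $J$ for all $\omega_0\in\mathcal K_p$.

\subsection{Notation and technical results}
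We identify $\R^2$ with $\mathbb C$ and write $x=re^{i\varphi}$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|\cdot\|_q=\|\cdot\|_{L^q}$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\mu$. We recall that
\begin{equation}\label{eq:BS}
\|K*f\|_\infty\lesssim\|f\|_1^{1/2}\|f\|_\infty^{1/2}.
\end{equation}
If $\partial_tf+\Div(bf)=\kappa\Delta f+g$ and $w\ge0$ is a weight, Kato's inequality gives
\begin{equation}\label{eq:Kato}
\frac{\mathrm d}{\mathrm dt}(w,|f|)\le(\partial_tw+b\cdot\nabla w+\kappa\Delta w,|f|)+(w,|g|).
\end{equation}
If $g=0$, $\Div b=0$ and $\kappa$ is constant, all $L^q$-norms of $f$ are nonincreasing, and Nash's estimate holds with a constant independent of $b$ (see \cite{CL}):
\begin{equation}\label{eq:Nash}
\|f(t)\|_\infty\lesssim(\kappa t)^{-1/q}\|f(0)\|_q .
\end{equation}
A function is $m$-fold symmetric if it is invariant under rotation by $2\pi/m$. Equation \eqref{eq:NS} preserves this symmetry. For such $f$, averaging the kernel over the rotations gives
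\begin{equation}\label{eq:multipole}
x\cdot(K*f)(x)=\frac1{2\pi}\im\int\frac{y^m}{x^m-y^m}f(y)\,\mathrm dy .
\end{equation}
A radial vorticity has a tangential velocity. Hence radial solutions of the heat equation solve \eqref{eq:NS}, and their velocities do not contribute to \eqref{eq:Kato} when $w$ is radial.

\section{Perturbation growth through scale separation}
\begin{theorem}\label{thm:upper}
Let $u$ and $\hat u$ have initial vorticities in $\mathcal K_p$, and let $\mu,\tol\in(0,\frac12]$. With $C$ depending only on $p$, $T$ and $\Theta$,
\[
\sup_{t\in I}\|(u-\hat u)(t)\|_2\le e^{C\mu^{-1/p}|\log\mu|}\|(u-\hat u)(0)\|_2,\qquad
\mathcal N(\tol,\mu)\le\tol^{-3}e^{C\mu^{-1/p}|\log\mu|}.
\]
\end{theorem}
\begin{proof}
By \eqref{eq:Nash}, $\|\omega(t)\|_2+\|\omega(t)\|_\infty\lesssim M:=1+(\mu t)^{-1/p}$. Split $u=\bar u+u'$ by a smooth cut-off at the frequency $k=(M/\mu)^{1/2}$. Summing over dyadic blocks gives $\|\nabla\bar u\|_\infty\lesssim M\log(2+k)$ and $\|u'\|_\infty\lesssim M/k$. For $v=u-\hat u$,
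\[
\frac12\frac{\mathrm d}{\mathrm dt}\|v\|_2^2+\mu\|\nabla v\|_2^2=-(v\cdot\nabla\bar u,v)+(u',v\cdot\nabla v)\le\mu\|\nabla v\|_2^2+CM\log(2+k)\|v\|_2^2 .
\]
Gronwall's lemma proves the first claim.

For the second, measure the integrals of $\omega_0$ over squares of side $h$ that tile a box of half-width about $2|\log h|$. There are $O(h^{-3})$ squares. Return the value of $J$ for any datum in $\mathcal K_p$ with the same integrals. The difference of the two data has zero mean on each square and on the exterior of the box. Its interior part is $O(h)$ in $\dot H^{-1}$ by Poincar\'e's inequality. Its exterior part $f$ satisfies $\|f\|_{\dot H^{-1}}\lesssim\||x|f\|_1+\|f\|_2\lesssim h$. So the initial velocities differ by $O(h)$ in $L^2$, and we choose $h$ using the first claim.
\end{proof}

\section{A linear model problem}\label{sec:lin}
Fix $m\ge3$. Let $X$ be the space of real $m$-fold symmetric functions for which the following norm is finite, and define the moment $Q$:
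\[
\|f\|_X=\int\langle x\rangle^{m+1}|f|\,\mathrm dx,\qquad Q(f)=\int\bar x^mf\,\mathrm dx .
\]
Let $W$ be a radial Schwartz function and write $K*W=\Omega(r)x^\perp$. The linearized Euler operator and its adjoint are
\[
Lf=-\Omega\,\partial_\varphi f-\mathcal Bf,\qquad \mathcal Bf=(K*f)\cdot\nabla W,\qquad L^*\phi=\Omega\,\partial_\varphi\phi+K*(\phi\nabla W).
\]
The map $y\mapsto K(\cdot-y)\cdot\nabla W$ is bounded and continuous in the norm of $X$. Because of the weight, $\mathcal B$ and $Q$ are therefore norm limits of finite rank operators $f\mapsto\sum(f,\phi_i)g_i$ with $\phi_i\in C_c^\infty$. In particular $e^{\tau L}$ is a compact perturbation of an isometry. For each $\gamma>0$, the spectrum in $\{\re s\ge\gamma\}$ then consists of finitely many eigenvalues of finite multiplicity, and the growth bound on the complementary spectral subspace is less than $\gamma$ \cite[Section V.3]{EN}.

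We call $W$ unstable if there is such an eigenvalue. We then let $\lambda$ be the largest real part and $\Pi$ the spectral projection for the eigenvalues with real part $\lambda$. We fix $\gamma\in(0,\lambda)$ above the real parts of the other eigenvalues, and a norm $|\cdot|$ on $\Pi X$.

The derivatives of the flow of $\Omega x^\perp$ grow polynomially in time. So $(s\pm\Omega\partial_\varphi)^{-1}$ preserves regularity for $\re s>0$, while convolution with $K$ gains a derivative. By iteration, the unstable generalized eigenfunctions of $L$ are Schwartz functions, and those of $L^*$ are bounded with all their derivatives. Eigenfunctions may be taken of the form $e=\Delta(\psi(r)e^{il\varphi})$ with $l\in m\mathbb Z\setminus\{0\}$. Writing $s=-ilc$, we obtain Rayleigh's equation
\begin{equation}\label{eq:Ray}
\psi''+\frac{\psi'}r-\frac{l^2}{r^2}\psi=\frac{W'}{r(\Omega-c)}\psi .
\end{equation}
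The corresponding eigenfunction of $L^*$ is $\psi e^{-il\varphi}/(\Omega-c)$. Being a nontrivial solution of \eqref{eq:Ray}, $\psi$ is asymptotic to nonzero multiples of $r^{|l|}$ at $0$ and of $r^{-|l|}$ at infinity. For $l=m$ the coefficient at infinity is $-Q(e)/(4\pi m)$, so $Q(e)\ne0$.

\subsection{Two unstable vortices}
The first profile is a smoothed piecewise constant vortex, as in \cite{CFMS}. A bound for the higher modes similar to the one below appears in \cite{Co}.

\begin{lemma}[The ring]\label{lem:ring}
For every $m\ge3$ there is an unstable radial $W\in C_c^\infty(\R^2\setminus\{0\})$ with zero mean whose only eigenvalues with real part $\lambda$ are a simple eigenvalue $s$ in the mode $l=m$ and its conjugate in the mode $l=-m$.
\end{lemma}
\begin{proof}
In the mode $l>0$, the unstable generalized eigenfunctions have the form $r^{-1}W'\xi e^{il\varphi}$, and $L$ acts on $\xi$ as $-il\mathcal M_l$, where
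\[
\mathcal M_l\xi=\Omega\xi+\int G_l(\cdot,r')\xi(r')\,\mathrm dW(r'),\qquad G_l(r,r')=\frac1{2l}\min\Big(\frac r{r'},\frac{r'}r\Big)^l .
\]
Take jumps $1$, $-1-d$, $d$ at the radii $r_1=(1-2/m)^{1/2}$, $1$, $r_3$, with $d$ chosen to give zero mean. Then $\mathcal M_m$ is a real $3\times3$ matrix. As $r_3\to\infty$ we have $d\to0$, and two eigenvalues tend to those of
\[
\frac1{2m}\begin{pmatrix}1&-r_1^m\\ r_1^m&1\end{pmatrix}.
\]
So there is exactly one unstable eigenvalue. It is simple, and its growth rate is close to $r_1^m/2$.

Now smooth each jump monotonically over a short interval and readjust $d$. Parametrize each interval by the normalized measure $|\mathrm dW|$. On the resulting fixed $L^2$-space, $\mathcal M_m$ converges in norm as the widths tend to zero. The non-real spectrum of the limit is that of the matrix, so the conclusion persists.

For $l\ge2m$, test $\mathcal M_l\xi=c\xi$ with $\bar\xi\,|\mathrm dW|$. Only pairs of points at which $W'$ has opposite signs contribute to the imaginary part. The Cauchy--Schwarz inequality gives $l|\im c|\le\frac12(1+d)\tilde r_1^{\,l}$, with $\tilde r_1$ close to $r_1$. Since $r_1^m\le e^{-1}$, these modes grow strictly more slowly.
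\end{proof}

For the ring we normalize the adjoint eigenfunction $\phi$ so that $\phi=\bar x^m$ near the origin, and identify $\Pi f$ with the complex number $z=(f,\phi)$. Then
\begin{equation}\label{eq:q}
Q(\Pi f)=qz\quad\text{with } q\neq0,\qquad\qquad K*(\phi\nabla W)=s\bar x^m\quad\text{near the origin}.
\end{equation}
The second identity is $L^*\phi=s\phi$ in the region where $\Omega=0$.

\begin{lemma}[The core]\label{lem:core}
For every sufficiently large integer $N$ there is $m\ge3$ such that $V=\Delta^{N-1}e^{-|x|^2/4}$ is unstable in $X$ and $Q$ does not vanish on $E:=\Pi X$.
\end{lemma}
The proof is in the Appendix. Note that $\theta^{-N}V(x/\sqrt\theta)$ solves the heat equation with time variable $\theta$.

\subsection{Stability of the spectral splitting}
Consider smooth solutions in $X$ of
\begin{equation}\label{eq:model}
\partial_\tau\zeta+\Div(b\zeta)=L\zeta+\kappa\Delta\zeta+f,\qquad0\le\kappa(\tau)\le\eta,\qquad|b|+|x\cdot b|\le\eta\langle x\rangle^2 .
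\end{equation}
Put $z=\Pi\zeta$ and
\[
H(\tau)=e^{\gamma\tau}\|\zeta(0)\|_X+\sup_{0\le\tau'\le\tau}e^{\gamma(\tau-\tau')}\|f(\tau')\|_X,\qquad Z(\tau)=\sup_{0\le\tau'\le\tau}e^{\gamma(\tau-\tau')}|z(\tau')| .
\]
The perturbation of $L$ is small only in a weak sense. We handle it in the manner of Keller and Liverani \cite{KL}.

\begin{lemma}\label{lem:model}
For an unstable profile the following hold.
\begin{enumerate}
\item[(i)] At each time, $|\dot z-Lz-\Pi f|\lesssim\eta\|\zeta\|_X$.
\item[(ii)] There is $C_1$ such that $\|\zeta\|_X\le C_1(H+Z)$ if $\eta$ is small enough. This also holds, with other constants, for $\Pi=0$ and any $\gamma>\lambda$.
\item[(iii)] For every $\beta>0$, $|Q(\zeta-\Pi\zeta)|\le\beta Z+C_\beta H$ if $\eta$ is small enough in terms of $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), test with the generalized eigenfunctions of $L^*$. Next, \eqref{eq:Kato} gives
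\begin{equation}\label{eq:crude}
\frac{\mathrm d}{\mathrm d\tau}\|\zeta\|_X\le C\eta\|\zeta\|_X+\|\mathcal B\zeta\|_X+\|f\|_X .
\end{equation}
Consider an interval $[\tau',\tau'+S]$ and let $F$ be the supremum of $\|f\|_X$ on it. By \eqref{eq:crude}, both $\zeta(\tau)$ and $d(\tau)=\zeta(\tau)-e^{(\tau-\tau')L}\zeta(\tau')$ have norm at most $C_S(\|\zeta(\tau')\|_X+F)$. For $\phi_i\in C_c^\infty$, the function $e^{\tau L^*}\phi_i$ has bounded derivatives, so Duhamel's formula gives
\[
|(d(\tau),\phi_i)|\le C_{S,\phi_i}(\eta\|\zeta(\tau')\|_X+F).
\]
By finite rank approximation, for any $\beta'>0$ and small $\eta$,
\begin{equation}\label{eq:weak}
\|\mathcal Bd(\tau)\|_X+|Q((1-\Pi)d(\tau))|\le\beta'\|\zeta(\tau')\|_X+C_{S,\beta'}F .
\end{equation}
Choose $\gamma_0\in(0,\gamma)$ with $\|e^{\tau L}(1-\Pi)\|\lesssim e^{\gamma_0\tau}$. Inserting \eqref{eq:weak} with $\beta'=1/S$ in \eqref{eq:crude}, we obtain
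\[
\|\zeta(\tau'+S)\|_X\le Ce^{\gamma_0S}\|\zeta(\tau')\|_X+C_S(|z(\tau')|+F),
\]
with $C$ independent of $S$. Fix $S$ with $Ce^{\gamma_0S}\le\frac12e^{\gamma S}$ and iterate. This proves (ii).

For (iii), use \eqref{eq:weak} with $\tau'=\tau-S$ and a new, larger $S$. By (ii),
\[
|Q((1-\Pi)\zeta(\tau))|\le Ce^{\gamma_0S}\|\zeta(\tau-S)\|_X+C_SF\le Ce^{(\gamma_0-\gamma)S}(H+Z)(\tau)+C_SH(\tau).
\]
For $\tau<S$, \eqref{eq:crude} gives $\|\zeta\|_X\le C_SH$.
\end{proof}

\section{Perturbation equation and backscatter}\label{sec:pert}
\subsection{The reference flow}
Given $\alpha<1/p$, fix $N\ge2$ and $m$ as in Lemma \ref{lem:core} with
\[
\alpha_N:=\frac{N-1}{pN}>\alpha .
\]
Let $W$ be the ring for this $m$. From now on $s,\lambda,\gamma,q,C_1$ refer to $W$, and $E$ refers to $V$.

For parameters $A=1+\epsilon\le\frac32$, $\sigma\in[1,2]$, and $\rho,a_0,\ell_0>0$, set
\[
a_j=a_0A^j,\qquad\ell_j=\ell_0\rho^j,\qquad0\le j\le n,
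\]
where $n$ is the first index with $a_n\ge|\log\mu|^2$. For the core, set
\[
t_*=\frac\sigma{a_n},\quad\ell_{n+1}=(\mu t_*)^{1/2},\quad\theta_0=\mu^{1/(pN)},\quad\theta=\theta_0+\frac t{t_*},\quad a_*=\frac{\theta^{-N}}{t_*},\quad\ell_*=\ell_{n+1}\theta^{1/2}.
\]
The reference flow is the exact radial solution
\[
\bar\omega=\bar\omega_*+\sum_{j=0}^n\bar\omega_j,\qquad\bar\omega_*=a_*V(x/\ell_*),\qquad\bar\omega_j=a_jW_j(x/\ell_j),\qquad W_j=e^{\mu t\ell_j^{-2}\Delta}W .
\]
We have $\|\bar\omega_*(0)\|_p\lesssim a_n\theta_0^{1/p}\to0$ as $\mu\to0$, and $\sum_j\|\bar\omega_j(0)\|_p\lesssim a_0\ell_0^{2/p}$ for small $\rho$. Hence, wherever the flow is centred, $2\bar\omega(0)\in\mathcal K_p$ once $\ell_0$ and $\mu$ are small.

\emph{Order of the parameters.} The constants of Sections \ref{sec:core} and \ref{sec:lower}, including $\sigma$ and $\epsilon$, are fixed first. Then $\rho$ is taken small, then $a_0$ and $\ell_0$ are chosen, and finally $\mu$ is taken small. Hidden constants do not depend on $\epsilon,\rho,a_0,\ell_0$ or on the index of a ring. We write $o(1)$ for quantities that tend to zero, uniformly in that index, when $\mu\to0$ and then $\rho\to0$. Note that $a_n$, $2^n$ and $\ell_n^{-1}$ are bounded by powers of $|\log\mu|$.

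\subsection{The perturbation equation}
Let $\omega=\bar\omega+\zeta$ be an $m$-fold symmetric solution, and let $v=K*\zeta$. Starting from a time $t_0$, we split $\zeta=\zeta_*+\sum_j\zeta_j$ by solving
\[
\partial_t\zeta_i+u\cdot\nabla\zeta_i-\mu\Delta\zeta_i=-v\cdot\nabla\bar\omega_i,\qquad\zeta_*(t_0)=\zeta(t_0),\qquad\zeta_j(t_0)=0 .
\]
Each $\omega_i=\bar\omega_i+\zeta_i$ is then advected and diffused without a source. For $i\in\{0,\dots,n,*\}$ define
\[
\tz_i=\ell_i^{m+2}\zeta_i(\ell_i\,\cdot),\qquad y_i=\|\tz_i\|_X,\qquad z_i=\Pi\tz_i,\qquad U_i=a_i\ell_i^{m+2},
\]
using the projection of the relevant profile. Thus $Q(\tz_i)=Q(\zeta_i)$, and $y_i/U_i$ is the relative size of the perturbation. For the rings, the maximum principle and \eqref{eq:BS} give
\begin{equation}\label{eq:vel}
\|K*\zeta_j\|_\infty\lesssim a_j\ell_j\min(1,y_j/U_j)^{1/2}.
\end{equation}
The whole flow inside ring $j$ is measured by
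\[
\omega_{>j}=\omega_*+\sum_{i>j}\omega_i,\qquad M_j=\int(\ell_{j+1}^2+|x|^2)^{m/2}|\omega_{>j}|\,\mathrm dx,\qquad U_j'=a_j\ell_{j+1}^{m+2}.
\]

\begin{lemma}\label{lem:coupling}
On bounded time intervals, $\tz_k$ as a function of $a_kt$ solves \eqref{eq:model} for the profile $W$, with $\eta\lesssim\rho+\|v\|_\infty/(a_k\ell_k)$. The force $f_k$ is a sum of contributions from the $\zeta_i$. Up to a constant, their norms are at most
\[
y_i\quad(i>k\text{ or }i=*),\qquad\rho y_k\quad(i=k),\qquad\rho^{m(k-i)}y_i\quad(i<k).
\]
For $j\ge k$, the joint contribution of $\zeta_*$ and the $\zeta_i$ with $i>j$ is also $O(M_j)$. If $i$ is the inner neighbour of $k$, its contribution to $(f_k,\phi)$ is $sQ(\zeta_i)+O(\rho y_i)$.
\end{lemma}
\begin{proof}
We have $\kappa=O(\mu^{1/2})$, and $W_k-W=O(\mu^{1/2})$ in every Schwartz seminorm. On a fixed disc about the origin, $W_k$ and $\nabla W_k$ are $O(\mu^l)$ for every $l$.

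The drift is $b=u(\ell_k\,\cdot)/(a_k\ell_k)-K*W$. The inner reference vortices contribute $O(\rho)$ in $L^\infty$. For the core this uses $p\ge2$, through $a_*\ell_*\lesssim a_n\mu^{1/2-1/p}\theta_0^{1/2}$. The outer ones contribute a tangential field of size $O(\rho\langle x\rangle^2)$, because $K*W$ vanishes near the origin. This gives the bound on $\eta$.

The contribution of $\zeta_k$ to $f_k$ is $-(K*\tz_k)\cdot\nabla(W_k-W)$. For $i\ne k$ it is $-(K*\hat\zeta_i)\cdot\nabla W_k$, where $\hat\zeta_i=\ell_k^{m+2}\zeta_i(\ell_k\,\cdot)$. By \eqref{eq:multipole}, the norm of the latter is at most
\[
C\int\big(\min(1,|y|^m)+O(\mu^l)\big)|\hat\zeta_i(y)|\,\mathrm dy .
\]
All length scales exceed $\mu$, so the stated bounds follow. Adding a radial function to $\zeta_i$ does not change its contribution, which gives the bound by $M_j$. Finally, by \eqref{eq:q},
\[
-((K*\hat\zeta_i)\cdot\nabla W,\phi)=(\hat\zeta_i,K*(\phi\nabla W))=(\hat\zeta_i,s\bar x^m+O(|x|^{m+1})). \qedhere
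\]
\end{proof}

\subsection{Backscatter from unobserved scales}
A method can measure the component of the datum along each unstable mode. We therefore excite these modes through the nonlinearity. Prescribed Reynolds stresses are produced by modulated shear waves, as in convex integration \cite{DS}.

\begin{proposition}\label{prop:seed}
There is a linear map $E\ni\vartheta\mapsto\zeta^\vartheta\in X$, with $\Pi\zeta^\vartheta=\vartheta$, that has the following property. Let $\log(1/g_0)$ be comparable to $\mu^{-\alpha_N}$. Let $\mathcal Z$ be a subspace of the Schwartz space of codimension at most $4\exp(\mu^{-\alpha})$. For small $\mu$ there are a time $t_0\le\exp(-\mu^{-\alpha})$ and $m$-fold symmetric data $\zeta(0)\in\mathcal Z$, continuous in $\vartheta$ for $|\vartheta|\le2$, such that $v(0)$ is supported in $\{|x|\lesssim\ell_*(0)\}$ and
\[
\|\zeta(0)\|_\infty+\|v(0)\|_2\le\exp(-\mu^{-\alpha}),\qquad\sup_{|\vartheta|\le2}\|g_0^{-1}\tz_*(t_0)-\zeta^\vartheta\|_X\to0\quad\text{as }\mu\to0 .
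\]
The convergence is uniform in $\mathcal Z$.
\end{proposition}
\begin{proof}
We use $\ell_*(0)$ and $\ell_*(0)^2/\mu$ as units of length and time. The viscosity is then $1$, and the reference velocity and its derivatives are $O(\mu^{-1})$. Define $h$ by $\mu\ell_*(0)^mh^{44}=g_0$. Then $|\log h|$ is comparable to $\mu^{-\alpha_N}$, and $\mathcal Z$ has codimension at most $1/h$. Put
\[
k=h^{-2},\qquad t_0=h^{1/10},\qquad t_1=h^{7/2}.
\]
Since $\ell_*(t_0)/\ell_*(0)\to1$, it suffices to obtain $h^{-44}\zeta(t_0)\to\zeta^\vartheta$ in $X$.

\smallskip\noindent{\bf Step 1. The stresses.}
Let $\Phi\ne0$ belong to the spectral subspace of $L^*$ dual to $E$. It is bounded and nonconstant, so its Hessian is not everywhere a multiple of the identity. Hence the functionals $\Phi\mapsto e\cdot\nabla^2\Phi(x)e^\perp$, with $|e|=1$, span the dual of that subspace. Choose a basis of them, given by pairs $(x_i,e_i)$ with distinct nonzero $|x_i|$, and smooth bumps $g_i$ concentrated near the $x_i$.

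Let $R_i^+$ be the sum of the $m$ rotated copies of $g_i^2e_i\otimes e_i$, and define $R_i^-$ in the same way with $e_i^\perp$. Then
\[
\zeta^i:=-\curl\Div R_i^+=\curl\Div R_i^-,
\]
and the $\Pi\zeta^i$ form a basis of $E$. For $\vartheta=\sum\vartheta_i\Pi\zeta^i$ put $\zeta^\vartheta=\sum\vartheta_i\zeta^i$ and $R^\vartheta=\sum|\vartheta_i|R_i^{\operatorname{sgn}\vartheta_i}$.

\smallskip\noindent{\bf Step 2. Waves that escape the measurements.}
Fix $\varrho\in C_c^\infty((0,1)^2)$ with $\int\varrho^2=1$. For one pair $(g,e)$ as above, consider the sum of the $m$ rotated copies of
\[
2h^{20}k^{-1}\nabla^\perp\big(g_h\sin(k\,e^\perp\!\cdot x)\big),\qquad g_h=g\sum_{\iota\in\mathbb Z^2}c_\iota\varrho(x/h-\iota),\qquad|c_\iota|\le1 .
\]
The requirement that its curl lie in $\mathcal Z$ imposes at most $1/h$ linear conditions on the finitely many relevant $c_\iota$. At an extreme point of the resulting polytope, all but at most $1/h$ of the coefficients equal $\pm1$. This is the standard rounding argument of discrepancy theory \cite{BF}. The exceptional cells have total area at most $h$, so $g_h^2=g^2+O(h)$ in $H^{-3}$.

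We thus obtain fields $w_i^\pm$, and we take $v(0)=\sum|\vartheta_i|^{1/2}w_i^{\operatorname{sgn}\vartheta_i}$. The supports are disjoint and $kh=1/h$. Integration by parts therefore gives
\begin{equation}\label{eq:wave}
\|v(0)\|_{H^l}\lesssim h^{20}k^l\quad(l\in\mathbb Z),\qquad\|v(0)\otimes v(0)-2h^{40}R^\vartheta\|_{H^{-3}}\lesssim h^{41}.
\end{equation}
Also $\|\zeta(0)\|_\infty\lesssim h^{16}$. Since the units are powers of $\mu$ up to logarithms, the smallness claims follow.

\smallskip\noindent{\bf Step 3. The initial layer.}
Let $S(t,t')$ be the propagator of the velocity equation linearized about the reference flow, and let $\mathbb P$ be the Leray projection. Since $t_0^{1/2}/\mu\to0$, the usual parabolic estimates hold for $0\le t'<t\le t_0$ and integers $l\le l'$:
\[
\|S(t,t')\|_{H^l\to H^{l'}}\lesssim(t-t')^{(l-l')/2},\qquad\|S(t,t')-1\|_{H^{l+2}\to H^l}\lesssim\mu^{-1}(t-t').
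\]
Let $v_1(t)=S(t,0)v(0)$. By \eqref{eq:wave}, $\|v_1(t)\|_{H^2}\lesssim h^{16}(1+k^2t)^{-l}$ for every $l$. For $t\ge t_1$ this is smaller than any power of $h$. Since $H^2$ is an algebra, $\|v-v_1\|_{H^2}\lesssim h^{32}$, and hence
\[
v(t_0)=-\int_0^{t_1}S(t_0,t)\,\mathbb P\Div(v_1\otimes v_1)\,\mathrm dt+O(h^{48})\quad\text{in }H^1 .
\]
The function $e^{-k^2t}v(0)$ solves the linearized equation with a residual of size $h^{19}ke^{-k^2t}$ in $L^2$. So it differs from $v_1$ by $O(h^{21})$ in $L^2$, and
\[
\int_0^{t_1}v_1\otimes v_1\,\mathrm dt=h^{44}\big(R^\vartheta+O(h^{1/2})\big)\quad\text{in }H^{-3}.
\]
Replacing $S(t_0,t)$ by $S(t_0,t_1)$ costs $O(h^{44}\mu^{-1}t_1t_0^{-3})$ in $H^1$. We conclude that
\[
\|h^{-44}\zeta(t_0)-\zeta^\vartheta\|_2\lesssim h^{1/2}t_0^{-5/2}+\mu^{-1}t_0\lesssim h^{1/11}.
\]
This gives convergence in the norm of $X$ on the disc $|x|\le h^{-1/(20(m+2))}$. By \eqref{eq:Kato} and $\|v\|_\infty\lesssim h^{16}$, we have $(\langle x\rangle^l,|\zeta(t_0)|)\le1$ for any fixed $l$ and small $\mu$. Taking $l$ large controls the exterior of the disc.
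\end{proof}

\section{Amplification by the core}\label{sec:core}
Given constants $\beta_0$, $D$ and $B\ge2$, we say that ring $j$ is \emph{primed} at a given time if
\begin{equation}\label{eq:primed}
y_j\le5C_1|z_j|,\qquad M_j+U_j'\le\beta_0|z_j|,\qquad|z_j|\le DU_j',\qquad y_k\le DB^{j-k}|z_j|\quad(k<j).
\end{equation}
Its unstable mode is then still small, but already outweighs the influence of all the vorticity inside it.

\begin{proposition}\label{prop:core}
There is $\sigma\in[1,2]$, and for each $\beta_0>0$ a constant $D$, such that the following holds for small $\rho$ and $\mu$. For every $\mathcal Z$, one of the data of Proposition \ref{prop:seed} makes ring $n$ primed, with $B=2$, at a time $T_{n+1}\le Dt_*$. Up to that time, $y_*+\sum y_k\to0$ as $\mu\to0$. From that time on, with constants independent of $\beta_0$,
\begin{equation}\label{eq:corebound}
\|\omega_*\|_1\lesssim a_n\ell_{n+1}^2,\qquad\|\omega_*\|_\infty\lesssim a_n .
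\end{equation}
\end{proposition}
\begin{proof}
We use $t_*$ and $\ell_{n+1}$ as units. The viscosity is then $1$, $a_n=\sigma$, and $\ell_n\to\infty$ as $\mu\to0$. Put $Y=\sum_k2^{k-n}y_k$. By \eqref{eq:vel}, the rings contribute $O((\ell_n^{-m}Y)^{1/2})$ to $\|v\|_\infty$. While $\|v\|_\infty\lesssim1$, Lemma \ref{lem:coupling} and \eqref{eq:crude} give
\begin{equation}\label{eq:Y}
\mathrm dY/\mathrm d\theta\lesssim Y+y_* .
\end{equation}
In the time $\tau=-\theta^{1-N}/(N-1)$, the function $\tz_*$ solves \eqref{eq:model} for the profile $V$, with
\[
\kappa=\theta^{N-1},\qquad b=-\frac\kappa2x+\theta^{N-1/2}\Big(v+\sum_jK*\bar\omega_j\Big)(\sqrt\theta\,x),\qquad f=\frac m2\kappa\tz_*+O(\ell_n^{-m}Y)
\]
for $\theta\le1$. The rings have bounded angular velocity. Hence $\eta\lesssim\theta_1$ as long as $\theta\le\theta_1\le1$ and $\|v\|_\infty\le1$.

\smallskip\noindent{\bf Step 1. Steering the perturbation.}
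Let $\gamma_V<\lambda_V$ be the exponents of $V$, and choose $\gamma_V<\gamma'<\lambda'<\lambda_V$. Give $E$ a Euclidean norm with $Lz\cdot z\ge\lambda'|z|^2$. Fix $z^\star\in E$ with $|z^\star|=\frac12$ and $Q(z^\star)\neq0$. For small constants $\theta_1$ and then $\delta_1$, put
\[
g(\tau)=\delta_1e^{\gamma'(\tau-\tau_1)},\qquad\tau_1=\tau(\theta_1).
\]
Since $\theta_0^{1-N}=\mu^{-\alpha_N}$, we may apply Proposition \ref{prop:seed} with $g_0$ equal to the value of $g$ at $t=0$, converted to the original units. At time $t_0$ we then have $\tz_*/g\to\zeta^\vartheta$, so $y_*\le C_2g$ with $C_2$ fixed.

We claim that, as long as $\theta\le\theta_1$ and $|z_*|\le g$,
\begin{equation}\label{eq:envelope}
y_*\le C_3g,\qquad Y\lesssim g,
\end{equation}
where $C_3$ is $C_2+2$ times the constant of Lemma \ref{lem:model}(ii) for $V$. Assume provisionally that $y_*\le2C_3g$ and $Y\le1$. As $\theta\to0$, $g$ vanishes faster than any power of $\theta$. So $y_*\le U_*$ if $\delta_1$ is small, and $\|\omega_*\|_1\lesssim\theta^{1-N}$. Now \eqref{eq:Nash} on $[\theta/2,\theta]$ gives $\|\zeta_*\|_\infty\lesssim\theta^{-N}$; for $\theta\le2\theta(t_0)$ we use the maximum principle instead. By \eqref{eq:BS},
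\[
\|v\|_\infty\le C(\theta_1)\delta_1^{1/2}+C\ell_n^{-m/2}\le1 .
\]
Thus \eqref{eq:Y} gives $Y\lesssim g$, and $\|f\|_X\lesssim\theta_1g$. For small $\theta_1$, Lemma \ref{lem:model}(ii) gives $y_*\le C_3g$. The claim follows by continuity.

When $|z_*|=g$, Lemma \ref{lem:model}(i) gives
\[
\frac{\mathrm d}{\mathrm d\tau}|z_*|\ge(\lambda'-C\theta_1)g>\gamma'g .
\]
Stop the solution at the first time $t\ge t_0$ at which $|z_*|\ge g$ or $\theta=\theta_1$. By this strict inequality, the stopping time is continuous in $\vartheta$, as in Wa\.zewski's method. The value of $z_*/g$ at that time is therefore a continuous function of $\vartheta$. It is close to the identity on the sphere $|\vartheta|=2$, so by Brouwer's theorem it takes the value $z^\star$. We fix such a $\vartheta$. Since $|z^\star|<1$, the bounds \eqref{eq:envelope} hold up to $\theta_1$, and $z_*(\theta_1)=\delta_1z^\star$. The bounds \eqref{eq:corebound} hold at $\theta_1$, and hence at all later times.

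\smallskip\noindent{\bf Step 2. The signal sent by the core.}
For $\theta\ge\theta_1$ let $P=\int(1+\theta^2+|x|^2)^{(m+1)/2}|\zeta_*|\,\mathrm dx$. With constants that now depend on $\theta_1$, we have $y_*\lesssim P$. While $Y\le\ell_n$, we have $\|v\|_\infty\lesssim1$ by \eqref{eq:corebound}, and \eqref{eq:Kato} gives
\[
\mathrm dP/\mathrm d\theta\lesssim\theta^{-1}P+\theta^{m+1}\ell_n^{-m}Y .
\]
Together with \eqref{eq:Y}, this shows that on any bounded interval, for small $\mu$,
\begin{equation}\label{eq:poly}
P\le C\delta_1(1+\theta)^C,\qquad Y\le C\delta_1e^{C\theta},
\end{equation}
where $C$ is independent of the interval and of $\delta_1$.

Take any sequence of these solutions along which $\delta_1\to0$ and $\mu\to0$ sufficiently fast. The subspaces $\mathcal Z$ and the parameters of the rings may vary. Locally in $\theta>0$, the functions $\zeta_*/\delta_1$ are bounded in $X$ and equicontinuous as distributions. Moreover $v\to0$ uniformly, and the velocity of the reference rings tends to zero locally. A subsequence therefore converges weakly, for every $\theta$, to a solution of
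\[
\partial_\theta\zeta_\infty+(K*\bar\omega_*)\cdot\nabla\zeta_\infty+(K*\zeta_\infty)\cdot\nabla\bar\omega_*=\Delta\zeta_\infty,\qquad\theta>0 .
\]
The limit is smooth by parabolic regularity. The moments $Q$ converge, because the weight in $X$ has degree $m+1$. In the scaled variables, the limit satisfies $y\le C_3e^{\gamma'(\tau-\tau_1)}$ for $\tau\le\tau_1$, and $z(\tau_1)=z^\star$.

These properties determine $\zeta_\infty$. Indeed, for the difference of two such solutions let $S=\sup_{\tau\le\tau_1}e^{-\gamma'\tau}y<\infty$. Integrating Lemma \ref{lem:model}(i) backwards from $z(\tau_1)=0$ gives $|z|\le C\theta_1Se^{\gamma'\tau}$, with $C$ independent of $\theta_1$. Then (ii), with the initial time tending to $-\infty$, gives $S\le C\theta_1S$. So $S=0$ for small $\theta_1$. In particular $\zeta_\infty$ does not depend on $\sigma$. In the same way, (iii) shows that $Q(\zeta_\infty(\theta_1))$ is close to $Q(z^\star)\ne0$ for small $\theta_1$.

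By \eqref{eq:poly}, the Laplace transform $\hat Q$ of $\theta\mapsto Q(\zeta_\infty(\theta))$ is analytic in the right half-plane. We have just seen that it is not identically zero. Fix $\sigma\in[1,2]$ with $\hat Q(\sigma s)\ne0$. Using \eqref{eq:poly} for the tail, we can fix $\theta_2$, and then $\delta_1$, independently of the other parameters, so that
\begin{equation}\label{eq:Laplace}
\Big|\int_{\theta(t_0)}^\theta e^{-\sigma s\theta'}Q(\zeta_*(\theta'))\,\mathrm d\theta'-\delta_1\hat Q(\sigma s)\Big|\le\frac14\delta_1|\hat Q(\sigma s)|
\end{equation}
on any bounded interval $[\theta_2,\theta_3]$, for small $\mu$.

\smallskip\noindent{\bf Step 3. The response of ring $n$.}
By Lemmas \ref{lem:model}(i) and \ref{lem:coupling},
\[
\mathrm dz_n/\mathrm d\theta=\sigma s\,(z_n+Q(\zeta_*))+O(\rho(Y+y_*)),\qquad z_n(t_0)=0 .
\]
Let $\rho$ be small in terms of $\theta_3$. By \eqref{eq:Laplace}, on $[\theta_2,\theta_3]$ the ratio of $|z_n|$ to $\delta_1|\sigma s\hat Q(\sigma s)|e^{\sigma\lambda\theta}$ lies in $[\frac12,\frac32]$. By \eqref{eq:poly}, $\|f_n\|_X$ grows at most polynomially in $\theta$, and so does $M_n$ for $\theta\ge\theta_1$. Lemma \ref{lem:model}(ii) gives
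\[
y_n\le C_1(3|z_n|+Ce^{\sigma\gamma\theta}),
\]
with $C$ independent of $\theta_3$. The first two conditions in \eqref{eq:primed} therefore hold at $\theta_3$ if $\theta_3$ is large in terms of $\beta_0$. By \eqref{eq:poly}, the other two hold with a constant $D$ depending on $\theta_3$. Finally, in the original units $y_*+\sum y_k\le C(\theta_3)2^nU_n'$, which tends to zero with $\mu$.
\end{proof}

\section{Transfer to the large scales and the lower bound}\label{sec:lower}
Once a ring has saturated we control it only through $M_j$, and its later motion could cancel the seed it has given to the next ring. We prevent this by taking the growth rates of neighbouring rings almost equal. The seed then gains a resonance factor $1/\epsilon$.

\begin{proposition}\label{prop:relay}
There are constants $\beta_0,\delta,\epsilon,B,D_0$ such that the following holds for each $D\ge D_0$ and small $\rho$ and $\mu$. Suppose that ring $j$ is primed at a time $T_{j+1}\ge T_{n+1}$ in a bounded interval. Then $|z_j|$ first reaches $\delta U_j$ at a time $T_j$ with
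\begin{equation}\label{eq:duration}
\bar\tau:=a_j(T_j-T_{j+1})=(1+o(1))\frac{m+2}\lambda\log\frac{\ell_j}{\ell_{j+1}} .
\end{equation}
If $j\ge1$, ring $j-1$ is primed at time $T_j$.
\end{proposition}
\begin{proof}
We use the time $\tau=a_j(t-T_{j+1})$ and put
\[
r=(|z_j|/U_j)^{1/2},\qquad Y=\max_{k<j}B^{k-j}y_k/|z_j|,\qquad C_4=C_1(5C_1+2).
\]
For a small constant $\beta_1>\beta_0$, consider the maximal interval on which
\begin{equation}\label{eq:boot}
r^2\le\delta,\qquad y_j\le2C_4|z_j|,\qquad M_j\le\beta_1|z_j|,\qquad Y\le\rho^{-1/2}.
\end{equation}
Steps 1 and 2 improve the last three bounds.

\smallskip\noindent{\bf Step 1. The active ring and the flow inside it.}
By \eqref{eq:vel} and \eqref{eq:corebound},
\[
\|v\|_\infty\lesssim a_j(\ell_{j+1}+r\ell_j),\qquad\|\omega_{>j}\|_1\lesssim a_j\ell_{j+1}^2 .
\]
Thus $\eta\lesssim\rho+r$ for ring $j$, and $\eta\lesssim\rho$ for the rings $k<j$. By Lemmas \ref{lem:coupling} and \ref{lem:model}(i),
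\begin{equation}\label{eq:zj}
\|f_j\|_X\lesssim M_j+o(1)|z_j|,\qquad\dot z_j=(s+e)z_j,\qquad|e|\lesssim r+M_j/|z_j|+o(1).
\end{equation}
For small $\delta$ and $\beta_1$, the logarithmic derivative of $|z_j|$ is at least $(\gamma+\lambda)/2$. So $Z=|z_j|$, and Lemma \ref{lem:model}(ii) gives $y_j\le C_4|z_j|$.

Since $\mu/\ell_{j+1}\lesssim a_j\ell_{j+1}$, inequality \eqref{eq:Kato} and H\"older's inequality give
\[
\frac{\mathrm d}{\mathrm d\tau}M_j^{1/m}\lesssim(U_j')^{1/m}(1+r\ell_j/\ell_{j+1}).
\]
Here $\int_0^\tau r\lesssim r(\tau)$ and $U_j'(r\ell_j/\ell_{j+1})^m\le\rho^2|z_j|$. Hence, for some $c>0$,
\begin{equation}\label{eq:M}
M_j\lesssim M_j(0)+\tau^mU_j'+\rho^2|z_j|\lesssim(\beta_0e^{-c\tau}+\rho^2)|z_j| .
\end{equation}
This improves the bound on $M_j$ if $\beta_0$ is small in terms of $\beta_1$. It also shows that
\begin{equation}\label{eq:e}
\int_{\tau'}^\tau|e|\lesssim e^{-c\tau'}+\delta^{1/2}+o(1)(\tau-\tau').
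\end{equation}

\smallskip\noindent{\bf Step 2. The outer rings.}
For $k<j$, Lemma \ref{lem:coupling} gives $B^{k-j}\|f_k\|_X\lesssim B^{-1}(1+Y)|z_j|$. Apply Lemma \ref{lem:model}(ii) with $\Pi=0$ and the exponent $\lambda(1+\epsilon/4)$. In the time $\tau$ this exponent is at most $\lambda(1-\epsilon/2)$, because $a_k\le a_j/A$. Dividing by $|z_j|$ and using \eqref{eq:e}, we get
\[
Y(\tau)\le C_\epsilon\Big(De^{-\epsilon\lambda\tau/4}+B^{-1}\sup_{\tau'\le\tau}e^{-\epsilon\lambda(\tau-\tau')/4}(1+Y(\tau'))\Big).
\]
With $B=\max(2,2C_\epsilon)$ it follows that
\begin{equation}\label{eq:outer}
Y\le1+2C_\epsilon De^{-\epsilon\lambda\tau/4}.
\end{equation}
So \eqref{eq:boot} holds until $r^2=\delta$. Now \eqref{eq:duration} follows from \eqref{eq:primed}, \eqref{eq:zj} and \eqref{eq:e}. In particular $1/\bar\tau=o(1)$.

\smallskip\noindent{\bf Step 3. Resonance.}
Apply Lemma \ref{lem:model}(iii) to ring $j$ with $\beta=|q|\lambda/(10|s|)$. This requires only that $\delta$ and $\rho$ be small. For $\tau\ge\bar\tau/2$ we have $H+M_j=o(1)|z_j|$. By Lemma \ref{lem:coupling}, the ratio $w=z_{j-1}/z_j$ then satisfies
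\[
\dot w=-\Big(\frac{\epsilon s}A+e\Big)w+\frac sA(q+e'),\qquad|e'|\le\beta+o(1).
\]
By \eqref{eq:outer}, $|w(\bar\tau/2)|\lesssim B$. For $\tau\ge3\bar\tau/4$ we therefore have
\[
w(\tau)=o(1)+\frac sA\int_{\bar\tau/2}^\tau\exp\Big(-\frac{\epsilon s}A(\tau-\tau')-\int_{\tau'}^\tau e\Big)(q+e')\,\mathrm d\tau' .
\]
Using \eqref{eq:e}, we obtain
\begin{equation}\label{eq:res}
|\epsilon w-q|\le|s|\beta/\lambda+C\delta^{1/2}+o(1)\le|q|/3 .
\end{equation}
This fixes $\delta$, independently of $\epsilon$.

\smallskip\noindent{\bf Step 4. The next ring is primed.}
Apply Lemma \ref{lem:model}(ii) to ring $j-1$ on $[3\bar\tau/4,\bar\tau]$. At the final time, \eqref{eq:res} gives $Z\le2|z_{j-1}|$. The initial term in $H$ is $o(1)|z_j|$, so $H\lesssim|z_j|\lesssim\epsilon|z_{j-1}|$. Thus $y_{j-1}\le5C_1|z_{j-1}|$ for small $\epsilon$. Next,
\[
M_{j-1}+U_{j-1}'\lesssim U_j+y_j+M_j+\ell_j^m\|\omega_{>j}\|_1\lesssim U_j,
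\]
whereas $|z_{j-1}|$ is comparable to $\delta U_j/\epsilon$. The second condition in \eqref{eq:primed} holds if $\epsilon$ is small in terms of $\beta_0\delta$. The last two hold for large $D_0$, by \eqref{eq:res} and \eqref{eq:outer}.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $2\le p<\infty$, $T>0$ and $0<\alpha<1/p$, and let $J$ be as in \eqref{eq:J}. There are $\tol>0$ and $\mu_0>0$ such that for every $\mu\in(0,\mu_0]$ some $\bar\omega_0\in\mathcal K_p$ has the following property. For any family of at most $\exp(\mu^{-\alpha})$ linear functionals there is $\omega_0\in\mathcal K_p$, on which they take the same values as on $\bar\omega_0$, such that
\[
\|\omega_0-\bar\omega_0\|_\infty+\|(u-\bar u)(0)\|_2\le\exp(-\mu^{-\alpha}),\qquad|J(u)-J(\bar u)|>2\,\tol .
\]
Consequently $\mathcal N(\tol,\mu)>\exp(\mu^{-\alpha})$.
\end{theorem}
\begin{proof}
{\bf Step 1. Choice of the data.}
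We have $(u,\Theta)=(\omega,\chi)$, where $\chi=-K*\Theta$ is bounded with all its derivatives. Since $\curl\Theta\not\equiv0$, the Fourier transform shows that $c_\chi=\partial_{\bar x}^m\chi/m!$ is nonzero at some point. We centre the reference flow there, take that point as the origin, and put $\bar\omega_0=\bar\omega(0)$. With the constants of Propositions \ref{prop:core} and \ref{prop:relay}, set
\[
\Lambda=\frac{m+2}\lambda|\log\rho|,\qquad a_0=\Big(\frac1\epsilon+\frac12\Big)\frac\Lambda T .
\]
Take $\ell_0\le\rho$ so small that $2\bar\omega_0\in\mathcal K_p$ for small $\mu$.

Let $\mathcal Z$ consist of the functions whose rotations by $l\pi/(2m)$, $l=0,1,2,3$, are annihilated by all the given functionals. Let $\zeta$ be the perturbation given by Proposition \ref{prop:core}. Its four rotations define solutions $u^0,\dots,u^3$. Their data lie in $\mathcal K_p$ and satisfy the required closeness and measurement conditions.

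\smallskip\noindent{\bf Step 2. Timing.}
Apply Proposition \ref{prop:relay} for $j=n,\dots,0$. Since $a_n\ge|\log\mu|^2$, we have $T_n\to0$ as $\mu\to0$. Summing \eqref{eq:duration} gives $a_0T_1=(1+o(1))\Lambda/\epsilon$. Hence
\[
a_0(T-T_1)=(\tfrac12+o(1))\Lambda,\qquad|z_0(T)|=\rho^{(m+2)/2+o(1)}U_0 .
\]
In particular $r=o(1)$ on $[T_1,T]$, so Lemma \ref{lem:model}(iii) applies with any $\beta$. On the second half of $[T_1,T]$ we therefore have
\begin{equation}\label{eq:final}
Q(\zeta_0)=(q+o(1))z_0,\qquad M_0=o(1)|z_0|,\qquad\mathrm dz_0/\mathrm dt=a_0(s+o(1))z_0 .
\end{equation}

\smallskip\noindent{\bf Step 3. The effect on $J$.}
By the $m$-fold symmetry of $\zeta$,
\[
\frac14\sum_{l=0}^3i^l(u^l-\bar u,\Theta)=(\zeta,\Psi),\qquad\Psi(x)=\frac1{4m}\sum_{l=0}^{4m-1}i^l\chi(e^{il\pi/(2m)}x).
\]
The only monomial of degree at most $m$ that survives this average is $\bar x^m$. So $\Psi=c_\chi\bar x^m+O(|x|^{m+1})$ and $|\Psi|\lesssim|x|^m$. Also, $\Psi$ annihilates radial functions. Where \eqref{eq:final} holds, it follows that
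\[
(\zeta,\Psi)=c_\chi Q(\zeta_0)+O(\ell_0y_0+M_0)=(c_\chi q+o(1))z_0 .
\]
At all earlier times, \eqref{eq:boot}, \eqref{eq:outer} and Proposition \ref{prop:core} give $|(\zeta,\Psi)|\le\rho|z_0(T)|$. Since $a_0T$ grows only like $|\log\rho|$, we also obtain
\[
\int_I(\zeta,\Psi)\,\mathrm dt=(c_\chi q+o(1))\frac{z_0(T)}{sa_0}.
\]
Now fix $\rho$ small. Both expressions are bounded away from zero independently of $\mu$ and of the functionals. So one of the $u^l$ has the required property.

Finally, given an adaptive method, take the functionals that it evaluates on $\bar\omega_0$. By induction it evaluates the same functionals on $\omega_0$ and returns the same answer. Its error exceeds $\tol$ for one of the two data.
\end{proof}

\begin{remark}
A planar flow is also a solution of the three-dimensional equations that is independent of $x_3$. The lower bound therefore holds on $\R^2\times(\R/\mathbb Z)$, for any class of data that contains these flows. For $p=\infty$, Yudovich's stability estimate \cite{Yu} is uniform in $\mu$, and $\mathcal N$ stays bounded as $\mu\to0$.
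\end{remark}

\section{Conclusion}
Theorems \ref{thm:upper} and \ref{thm:lower} prove \eqref{eq:main}. For every nontrivial average \eqref{eq:J}, they give
\[
\lim_{\tol\to0}\liminf_{\mu\to0}\frac{\log\log\mathcal N(\tol,\mu)}{\log(1/\mu)}=\lim_{\tol\to0}\limsup_{\mu\to0}\frac{\log\log\mathcal N(\tol,\mu)}{\log(1/\mu)}=\frac1p .
\]
An error estimate for LES with moderate constants must therefore use more than a $W^{1,p}$-bound on the flow, for instance the spectral gap of \cite{BHL}. This remains true when only averages are requested and the viscous scale is resolved.

The result concerns the worst case, on the whole plane, over a fixed time interval. The tolerance in Theorem \ref{thm:lower} is independent of the viscosity, but it depends on $\alpha$ and may be very small. We make no claim about typical data, ensemble averages, or averages over infinite time.

\section*{Appendix}
\subsection*{Proof of Lemma \ref{lem:core}}
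\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
For large $N$ the profile oscillates rapidly. We find an eigenvalue of an averaged Rayleigh equation and show that it persists.

The angular velocity of $V$ solves $\Omega''+(3/r+r/2)\Omega'+N\Omega=0$. Instability is unaffected by dilation and by multiplication by a nonzero real number. With $\nu=(4N)^{-1/2}$, we may therefore assume that
\[
\Omega''+(3/r+2\nu^2r)\Omega'+\Omega=0,\qquad\Omega(0)=\tfrac12,\qquad V'/r=-\Omega-2\nu^2r\Omega' .
\]
The function $\Omega$ is entire, and it tends to $J_1(r)/r$ locally uniformly as $\nu\to0$. Here $J_l$ denotes the Bessel function. The function $f=r^{3/2}e^{\nu^2r^2/2}\Omega$ solves
\[
f''+(1-\tfrac34r^{-2}-4\nu^2-\nu^4r^2)f=0 .
\]
Write $x=\re r$ and $R=\nu x$. For any fixed $R_1$, variation of constants gives
\begin{equation}\label{eq:asym}
\Omega(r)=\nu^{3/2}a(R)\cos(r-\tfrac{3\pi}4)+O(x^{-5/2}),\qquad a(R)=\sqrt{2/\pi}\,R^{-3/2}e^{-R^2/2},
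\end{equation}
for $1\le x\le R_1/\nu$ and $|\im r|\le2$. By Cauchy's estimates, the expansion may be differentiated in a smaller strip.

In \eqref{eq:Ray}, take $l=m$ even and $c=i\nu^{3/2}\gamma$, where $\gamma$ now ranges over a compact subset of the right half-plane. The function $r(\Omega-c)$ solves \eqref{eq:Ray} with $l=1$. The substitution $\psi=r(\Omega-c)\xi$ therefore gives
\begin{equation}\label{eq:sys}
\xi'=F/P,\qquad F'=(m^2-1)r^{-2}P\xi,\qquad P=r^3(\Omega-c)^2 .
\end{equation}
Replace $P$ and $1/P$ by their averages over the phase in \eqref{eq:asym}. For $\Xi=-\nu\xi$ this leads to
\begin{equation}\label{eq:avg}
\frac{\mathrm d\Xi}{\mathrm dR}=\frac{\gamma F}{R^3(a^2+\gamma^2)^{3/2}},\qquad\frac{\mathrm dF}{\mathrm dR}=(m^2-1)R\Big(\gamma^2-\frac{a^2}2\Big)\Xi .
\end{equation}
By Volterra iteration, \eqref{eq:avg} has a unique solution with $F\to1$ and $\Xi=O(R^{5/2})$ as $R\to0$. We call it the regular solution. It is analytic in $\gamma$. At infinity, the solutions behave like $\Xi\sim R^{-1\pm m}$.

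\smallskip\noindent{\bf Step 1. An eigenvalue of the averaged problem.}
For real $\gamma>0$, define $R_\gamma$ by $a(R_\gamma)=\sqrt2\gamma$. Let $\mathcal U_1$ be the set of $\gamma$ for which the regular $\Xi$ has a positive zero. Let $\mathcal U_2$ be the set for which, at some $R>R_\gamma$, we have $F(R)>0$ and $\Xi>0$ on $(0,R]$. In the second case $\Xi$ increases from then on. Both sets are open, and they are disjoint.

By Sturm comparison, $1\in\mathcal U_1$ if $m$ is large. Fix such an even $m\ge4$. As long as $F>0$ in $(0,R_\gamma]$, we have
\[
0\le\Xi\le\int_0^R\frac{\gamma\,\mathrm dR'}{(R'a(R'))^3}\lesssim\frac{\gamma\min(R,1/R)}{R^3a^3},\qquad
1-F\lesssim\int_0^{R_\gamma}\frac\gamma a\,\frac{\min(R,1/R)}{R^2}\,\mathrm dR .
\]
The last integral tends to zero with $\gamma$ by dominated convergence, since $\gamma/a\lesssim\min(1,R^{3/2})$. So small $\gamma$ belong to $\mathcal U_2$.

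By connectedness, some $\gamma_*>0$ belongs to neither set. For this value, $\Xi$ is positive and eventually nonincreasing, so it is the decaying solution. The Wronskian of the regular and the decaying solutions thus vanishes at $\gamma_*$, and does not vanish on $\mathcal U_2$. By analyticity, its zero at $\gamma_*$ is isolated.

\smallskip\noindent{\bf Step 2. Convergence of the regular solution.}
To avoid the points at which $P$ nearly vanishes, we use the contour
\[
r(x)=x-i\beta x^{3/2}\Omega'(x),\qquad0\le x\le R_1/\nu,
\]
with $\beta>0$ small. Taylor's formula and \eqref{eq:asym} give
\[
\im\Omega(r(x))=-\beta x^{3/2}\Omega'(x)^2(1+O(\beta^2))\le0 .
\]
The same holds for all smaller $\beta$. So $\Omega\ne c$ between the contour and the real axis, and the solution of \eqref{eq:sys} continues analytically to the contour.

On the contour, $|\Omega|\gtrsim\langle x\rangle^{-3/2}$. This follows from the real part where $\langle x\rangle^{3/2}|\Omega'(x)|$ is small, and from the imaginary part elsewhere. Also $|\Omega-c|\gtrsim|\Omega|$, because $\im\Omega\le0$ and $\arg c$ stays in a compact subset of $(0,\pi)$. Hence $P$ and $1/P$ are bounded on the contour for $x\ge1$.

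The contour meets the real axis at the zeros of $\Omega'$. Let $x_0<x_1<\dots$ be every second zero, with $x_0$ large but bounded as $\nu\to0$. Between $x_i$ and $x_{i+1}$ we may use \eqref{eq:asym} with $R$ frozen, both in $P$ and in the contour, with an error $O(1/x)$. By Cauchy's theorem, $\int P^{\pm1}\mathrm dr$ over this arc equals $2\pi$ times the phase average, up to $O(1/x)$. The average of $1/P$ is $O(R^{3/2})$. Therefore
\[
G(x):=\int_{x_0}^{r(x)}\frac{\mathrm dr}P\qquad\text{satisfies}\qquad|G|\lesssim\bar G:=\nu^{-1}R^{5/2}+\log x .
\]

Up to $x_0$, the coefficient on the right of \eqref{eq:Ray} tends to $-1$ on the contour. So the suitably normalized regular solution $\psi$ tends to $J_m$. Consequently $\xi(x_0)=O(1)$, and
\[
F(x_0)\to x_0(J_1J_m'-J_1'J_m)(x_0)=F_0+O(1/x_0),\qquad F_0=\frac2\pi\sin\frac{(m-1)\pi}2\ne0 .
\]
For $x\ge x_0$, integration by parts and \eqref{eq:sys} give
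\[
\xi=\xi(x_0)+GF-\int GF'\,\mathrm dr,\qquad|F'|\lesssim\frac{|\xi|}{x^2},\qquad\int_{x_0}^x\frac{\bar G(x')}{x'^2}\,\mathrm dx'\lesssim R^{3/2}+\frac{\log x_0}{x_0}.
\]
For large $x_0$ and small $R$ and $\nu$, a continuity argument now gives
\[
|\xi|\lesssim\bar G,\qquad|F-F_0|\lesssim R^{3/2}+x_0^{-1}\log x_0 .
\]
On compact subintervals of $(0,R_1]$, the coefficients of the system for $(-\nu\xi,F)$ are bounded and converge weakly to those of \eqref{eq:avg}. Every subsequential limit thus solves \eqref{eq:avg}. Since $x_0$ can be arbitrarily large, the last bounds identify the limit as $F_0$ times the regular solution. The convergence is uniform in $\gamma$.

\smallskip\noindent{\bf Step 3. Matching.}
The function $\Omega^2+\Omega'^2$ decreases on the positive real axis. So if $R_1$ is large, $|\Omega/c|$ is uniformly small for $r\ge R_1/(2\nu)$. In the variable $\log r$, the pair $(\xi,F/(c^2r^2))$ then solves a small perturbation of a constant system with exponents $-1\pm m$. This system has a decaying solution, unique up to a factor, analytic in $\gamma$, and with a uniform decay rate. By averaging on the real axis, it converges to the decaying solution of \eqref{eq:avg}.

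Evaluate the Wronskian of the two solutions at points $x_i$ with $\nu x_i\to R_1$. It converges uniformly near $\gamma_*$ to a nonzero multiple of the Wronskian of Step 1. By Hurwitz's theorem it has a zero near $\gamma_*$ for all large $N$. This gives an eigenvalue $-imc$ of $L$ with positive real part.

Finally, among the $m$-fold symmetric functions choose an eigenfunction of maximal growth rate in a mode $l>0$, and replace $m$ by $l$. Unstable eigenfunctions are Schwartz functions, so the change of weight does not affect them. The real part of this eigenfunction then belongs to $E$, and its moment $Q$ is nonzero. \qed

\end{document}
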